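\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Gel'fand's problem without unique continuation]{Gel'fand's problem for semilinear waves without unique continuation: sub-Riemannian manifolds and arbitrary elastic bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study inverse problems for the equation $\p_t^2u+Au+|u|^2u=f$ on a compact manifold, with sources and measurements in an arbitrarily small open set. Using higher order linearization, we show that the source-to-solution map determines the manifold, the operator $A$ and the boundary condition up to isomorphism. Here $A$ is either a smooth sub-Laplacian with a potential, or an elliptic system that has, at each point, one simple wave speed in one direction. The latter condition holds for every elastic tensor in dimensions two and three. Hence the data determine the shape of an elastic body, its cavities, its density and all components of its stiffness tensor.

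We assume no analyticity, genericity, convexity or non-trapping. The proof does not use unique continuation: the nonlinearity itself moves the sources and the receivers into the unknown region.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the recovery of a time independent medium from local measurements of solutions to
\[
\p_t^2u+Au+|u|^2u=f .
\]
Our tool is \emph{higher order linearization}. When the equation is differentiated with respect to several small parameters in the source, products of linear waves appear as new sources. We use these products to replace the unique continuation principle.

The linear version of the question is Gel'fand's inverse problem. For the Laplace--Beltrami operator it was solved by the boundary control method \cite{BK,KKL}. That method needs a single wave speed and Tataru's unique continuation theorem \cite{Ta}, and there are two basic settings where it does not apply. For sub-Laplacians, unique continuation can fail after adding a smooth potential \cite{Ba}, and the results of \cite{LL} for the wave equation require analyticity. In anisotropic elasticity there are several speeds whose multiplicities vary, and the available unique continuation theorems require structural conditions, see \cite{HLNS}. The recent solution of the smooth anisotropic Calder\'on problem \cite{OA1} concerns Riemannian metrics and covers neither setting.

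Kurylev, Lassas and Uhlmann \cite{KLU} discovered that the interaction of nonlinear waves determines a Lorentzian geometry. Their result was extended to disjoint sources and receivers in \cite{FLO}, and to manifolds with null-convex boundary in \cite{HUZ}. These works use the global geometry of light rays. Higher order linearization was brought to elliptic equations in \cite{FO,LLLS1}. Our starting point is the work \cite{LLLS2} of Lassas, Liimatainen, Lin and Salo, who recovered an unknown boundary together with the nonlinearity from partial data. From it we take the induction on the order of linearization, and the detection of an unknown boundary through its boundary condition. In \cite{LLLS2} the linear part is the Laplacian. Here the linear part is the main unknown.

We now give the setting. A \emph{medium} consists of a compact connected smooth manifold $M$ of dimension $n\ge2$ with interior $M^\circ$, a smooth positive density $\mu$, a real vector bundle $E$ with an inner product, and an operator $A$ in $L^2(M;E)$. We assume that $A$ is self-adjoint and bounded below, and that it acts as a second order differential operator with smooth real coefficients. Its principal symbol $\Gamma(x,\xi)$ is normalized so that $-\Delta$ has symbol $|\xi|^2$. One of the following conditions is required.

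\begin{itemize}
\item[(S)] $\p M=\emptyset$, $E=M\times\R$ and $A=\sum_iX_i^*X_i+q$. The vector fields $X_i$ are bracket generating, and at each point they span a space of dimension at least two.
\item[(E)] $\Gamma(x,\xi)>0$ for $\xi\ne0$, and for each $x$ there is some $\xi\neq0$ for which $\Gamma(x,\xi)$ has a simple eigenvalue. The domain of $A$ consists of the $H^2$ sections that satisfy elliptic (Lopatinskii--Shapiro) differential boundary conditions of order at most one.
\end{itemize}

Let $U\subset M^\circ$ be open and nonempty. For $T>0$ and sufficiently small $f\in C_c^\infty((0,T)\times U;E)$, the problem
\begin{equation}\label{main}
\begin{cases}
\p_t^2u+Au+|u|^2u=f&\text{in }(0,T)\times M,\\
u=\p_tu=0&\text{at }t=0
\end{cases}
\end{equation}
has a unique small solution (see Section \ref{sec2}). The \emph{source-to-solution map} is $L(f)=u|_{(0,T)\times U}$. We write $L_1=L_2$ if two such maps agree for every $T$ and all sufficiently small $f$.

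\begin{thm}[Global uniqueness]\label{thm1}
Let $(M_j,\mu_j,E_j,A_j)$, $j=1,2$, be media satisfying \textup{(S)} or \textup{(E)}. Let $U$ be a nonempty open subset of both $M_1^\circ$ and $M_2^\circ$, over which the densities, the bundles and the inner products agree. Assume that $L_1=L_2$. Then there are a diffeomorphism $\Psi:M_1^\circ\to M_2^\circ$ with $\Psi^*\mu_2=\mu_1$ and a bundle isometry $\Phi$ covering $\Psi$, both equal to the identity over $U$, such that
\[
\Phi A_1=A_2\Phi
\]
as self-adjoint operators. In particular, the boundary conditions correspond.
\end{thm}

The first application is Gel'fand's problem in sub-Riemannian geometry.

\begin{thm}[Sub-Riemannian manifolds]\label{thm2}
Let $M_j$, $j=1,2$, be closed connected manifolds with smooth sub-Riemannian metrics on bracket generating distributions, and with smooth volumes $\mu_j$ that agree on a common nonempty open set $U$. Let $A_j=-\Delta_j+q_j$, where $\Delta_j$ is the sub-Laplacian and $q_j\in C^\infty(M_j;\R)$. If $L_1=L_2$, then there is a smooth sub-Riemannian isometry $\Psi:M_1\to M_2$ with $\Psi|_U=\mathrm{id}$, $\Psi^*\mu_2=\mu_1$ and $q_2\circ\Psi=q_1$.
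\end{thm}

The step is arbitrary, the growth vector may vary, and abnormal geodesics are allowed. We are not aware of a published uniqueness theorem for general smooth sub-Riemannian structures, for either linear or nonlinear waves.

The second application is to elasticity. Let $\Omega\subset\R^n$, $n\in\{2,3\}$, be a bounded connected domain with smooth boundary and outer normal $\nu$. Let $\rho,\kappa\in C^\infty(\overline\Omega)$ be positive. Let $C=(C_{ijkl})$ be smooth on $\overline\Omega$, satisfy $C_{ijkl}=C_{jikl}=C_{klij}$, and be positive definite on symmetric matrices. Consider
\begin{equation}\label{elastic}
\begin{cases}
\rho\,\p_t^2u-\operatorname{div}(C\nabla u)+\kappa|u|^2u=f&\text{in }(0,T)\times\Omega,\\
(C\nabla u)\nu=0&\text{on }(0,T)\times\p\Omega,\\
u=\p_tu=0&\text{at }t=0 .
\end{cases}
\end{equation}

\begin{thm}[Simultaneous recovery: Unknown body and coefficients]\label{thm3}
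Let $(\Omega_j,\rho_j,C_j,\kappa_j)$, $j=1,2$, be as above, and let $U\subset\Omega_1\cap\Omega_2$ be open and nonempty. If the source-to-solution maps of \eqref{elastic} on $U$ agree, then
\[
\Omega_1=\Omega_2,\qquad \rho_1=\rho_2,\qquad C_1=C_2,\qquad\kappa_1=\kappa_2 .
\]
\end{thm}

Theorem \ref{thm3} covers \emph{every} smooth stiffness tensor, and the symmetry class may change from point to point. The boundary may be disconnected, so unknown cavities are included.

For isotropic linear media, uniqueness was proved under a foliation condition in \cite{SUV}, and recently with full boundary data in \cite{OA2,DDDZ}. Nonlinear elastic waves were used in \cite{HUW,UZ1,UZ2}. The last of these, which is the closest earlier work, treats isotropic media with non-trapping wave speeds. The results for anisotropic linear media concern special transversely isotropic tensors \cite{MR}, piecewise homogeneous or piecewise analytic tensors \cite{HNZ,CNO}, linearized problems \cite{LMOSZ}, recovery from a slowness surface \cite{HILV}, and boundary values of generic tensors \cite{ISSW}.

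The sources may also be placed on the boundary.

\begin{cor}[Partial data]\label{cor}
Let $\Sigma$ be a nonempty open subset of both $\p\Omega_1$ and $\p\Omega_2$, with the two domains on the same side of $\Sigma$. Assume that the coefficients agree to infinite order on $\Sigma$. Let $u_j$ solve \eqref{elastic} with $f=0$ and with boundary traction $g\in C_c^\infty((0,T)\times\Sigma;\R^n)$. If $u_1=u_2$ on $(0,T)\times\Sigma$ for every $T$ and all small $g$, then the conclusion of Theorem \ref{thm3} holds.
\end{cor}

The proofs combine two observations. First, since the medium does not depend on time, analytic continuation in the frequencies gives the interactions of any mixture of forward and backward waves. These interactions are symmetric, so any source can be exchanged with the receiver. This is a classical analogue of the generalized retarded functions of quantum field theory \cite{Ar,Ru}. Second, a short pulse and its time reversal meet at a single point, where they measure any other wave. Thus the receivers can be moved slightly beyond the known region, and by symmetry the sources can follow. We only use rays of one polarization, over an arbitrarily short distance.

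\begin{rmk}
The nonlinearity is essential, and we make no claim about the linear problems. In Theorem \ref{thm3} it depends on the displacement, and quasilinear elasticity is not covered. We also use arbitrarily long observation times.
\end{rmk}

Section \ref{sec2} sets up the linearizations, and Section \ref{sec3} constructs the local measurement. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec4}. Theorem \ref{thm3} and Corollary \ref{cor} are proved in Section \ref{sec5}. Appendix \ref{app} contains the proof of a lemma on wave packets.

\section{Linearizations with forward and backward waves}\label{sec2}

Fix a medium and let $P=\p_t^2+A$. We allow complex valued sections and extend the inner product $\la\cdot,\cdot\ra$ bilinearly. Integrals without a domain are over $\R\times M$ with respect to $dt\,d\mu$.

By H\"ormander's theorem \cite{Ho} in case (S), and by elliptic regularity in case (E), there is $\epsilon>0$ such that
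\begin{equation}\label{reg}
\|u\|_{H^{k+\epsilon}}\le C_k(\|Au\|_{H^k}+\|u\|_{L^2}),\qquad k\ge0,
\end{equation}
for all $u$ in the domain of $A$ for which the right hand side is finite. Hence the spectrum is discrete. Choose $\sigma_*\ge0$ with $A\ge-\sigma_*^2$. The resolvent $R(s)=(A+s^2)^{-1}$ is meromorphic, with poles in $|\operatorname{Re}s|\le\sigma_*$. Iterating \eqref{reg} shows that its norm on each $H^k$ is polynomially bounded on every line $\operatorname{Re}s=\sigma$ with $|\sigma|>\sigma_*$.

For such $\sigma$, let $\mathcal X_\sigma=\{u:e^{-\sigma t}u\in H^k(\R\times M)\text{ for all }k\}$. Multiplying the Laplace transform by $R(s)$ defines a continuous inverse $G_\sigma$ of $P$ on $\mathcal X_\sigma$. It is the forward solution operator $G_+$ if $\sigma>0$, and the backward one $G_-$ if $\sigma<0$. Its transpose is $G_{-\sigma}$. Expansion in eigenfunctions shows that, on a bounded time interval, $G_\pm$ is compact from $L^2_{t,x}$ to $C_tL^2_x$.

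For the direct problem, let $k$ be a large even integer. Consider the sections on $(-\infty,T)\times M$ that vanish for $t<0$ and have $k$ derivatives in $L^2$. In case (S) we count only derivatives along $\p_t$ and the $X_i$. This space is closed under products. It is preserved by $G_+$, by the energy estimate for time derivatives together with elliptic regularity in case (E), or the estimates of \cite{RS} in case (S). The implicit function theorem now gives a unique small solution of \eqref{main}, which depends smoothly on $f$.

The third derivative of $|u|^2u$ is
\[
N(a,b,c)=2\big(\la a,b\ra c+\la a,c\ra b+\la b,c\ra a\big).
\]
A \emph{family} is a finite collection of sources $f_i\in C_c^\infty(\R\times M^\circ;E)$ and real \emph{weights} $\sigma_i$, $i\in I$, such that $\sigma_J=\sum_{i\in J}\sigma_i$ satisfies $|\sigma_J|>\sigma_*$ for every nonempty $J\subset I$. Its \emph{fields} $u_J\in\mathcal X_{\sigma_J}$ are defined by
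\begin{equation}\label{fields}
u_{\{i\}}=G_{\sigma_i}f_i,\qquad
u_J=-G_{\sigma_J}\sum N(u_{J_1},u_{J_2},u_{J_3})\quad(|J|\ge2).
\end{equation}
The sum is over the unordered partitions of $J$ into three nonempty sets. Suppose that all weights are positive and the sources are real and supported in $t>0$. Then \eqref{fields} are the linearizations of \eqref{main}: the field $u_I$ is $\prod_{i\in I}\p_{\epsilon_i}u|_{\epsilon=0}$ for the source $\sum\epsilon_if_i$.

Add one more source $f_*$ with weight $-\sigma_I$, and define the \emph{amplitude}
\[
\mathcal A=\int\la f_*,u_I\ra .
\]

\begin{lem}\label{sym}
The amplitude does not change if the role of $f_*$ is given to any of the other sources.
\end{lem}

\begin{proof}
Unfolding \eqref{fields} writes $\mathcal A$ as a sum over all trees whose leaves are labelled by $I\cup\{*\}$ and whose inner vertices have degree four. Each vertex carries the symmetric form $-\int\la N(\cdot,\cdot,\cdot),\cdot\ra$. Each edge carries $G_{\sigma_J}$, where $J$ is the set of leaves on the side away from $*$. The total weight is zero, so reading the edge from the other side gives $G_{-\sigma_J}$, which is the transpose. Hence the value of each tree is independent of the distinguished leaf.
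\end{proof}

When the weights have mixed signs, the fields are not linearizations of \eqref{main}. The data still determine them.

\begin{lem}\label{cont}
Under the assumptions of Theorem \ref{thm1}, $u_I^{(1)}=u_I^{(2)}$ on $\R\times U$ for every family with sources in $\R\times U$.
\end{lem}

\begin{proof}
For positive weights this follows by differentiating $L_1=L_2$, using multilinearity and translation in time. For general weights it is enough, by density, to consider $f_i=\chi_i(t)g_i(x)$. Define $W_J(s)$ by
\[
W_{\{i\}}=R(s_i)g_i,\qquad W_J=-R(s_J)\sum N(W_{J_1},W_{J_2},W_{J_3}),
\]
where $s_J=\sum_{i\in J}s_i$. With $\hat\chi_i$ denoting the Laplace transform,
\begin{equation}\label{laplace}
u_I(t)=(2\pi)^{-|I|}\int_{\operatorname{Re}s_i=\sigma_i}e^{ts_I}\,W_I(s)\prod_{i\in I}\hat\chi_i(s_i)\,d\operatorname{Im}s .
\end{equation}
The products $\prod\hat\chi_i$ span a dense subspace of the Schwartz space in $\operatorname{Im}s$. Taking $t=0$ and positive weights, we obtain $W_I^{(1)}=W_I^{(2)}$ on $U$ when all $\operatorname{Re}s_i>\sigma_*$. Both sides are holomorphic off a locally finite union of complex hyperplanes $\{s_J=\text{const}\}$. The complement of this union is connected, so they agree on all of it. Now \eqref{laplace} gives the claim.
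\end{proof}

\section{Measuring beyond the known region}\label{sec3}

We first choose the point where the known region will be enlarged.

\begin{lem}\label{point}
Let $K\subsetneq M^\circ$ be open and nonempty. There are a coordinate ball $B\subset K$, a point $x_0\in\p B\cap(M^\circ\setminus K)$ with outer unit normal $\nu$, and covectors $\xi_0,\eta_0$ with the following properties.
\begin{itemize}
\item[(a)] $\Gamma(x_0,\nu)>0$.
\item[(b)] $1$ is a simple eigenvalue of $\Gamma(x_0,\xi_0)$. If $h(x,\xi)^2$ is its smooth continuation, $h>0$, then $v=\p_\xi h(x_0,\xi_0)$ satisfies $\nu\cdot v>0$.
\item[(c)] $\eta_0\cdot v=0$ and $\Gamma(x_0,\eta_0)>0$.
\end{itemize}
\end{lem}

\begin{proof}
Consider case (S). By Bony's theorem \cite{Bo}, a closed set is invariant under the flow of any smooth vector field that is annihilated by the normals of all balls touching the set from outside. By Chow's theorem, $M\setminus K$ is not invariant under all the $X_i$. This gives a ball with (a). Let $\xi_0$ be the positive multiple of $\nu$ with $\Gamma(x_0,\xi_0)=1$. The quadratic form $\Gamma(x_0,\cdot)$ has rank at least two, so there is $\eta_0$ orthogonal to $\nu$ for this form with $\Gamma(x_0,\eta_0)>0$.

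In case (E) take any ball in $K$ that touches $M^\circ\setminus K$. Only (b) needs proof. Since $\det(\tau-\Gamma(x_0,\xi))$ has a simple root for some $\xi$, one of its irreducible factors, as a polynomial in $(\tau,\xi)$, is not repeated. Hence there is a simple eigenvalue $h^2$ for all $\xi$ outside a proper algebraic set. If $e$ is a unit eigenvector, then $\p_\xi h^2=\la e,\p_\xi\Gamma e\ra$, so $\p_\xi h$ is bounded uniformly in such $\xi$. Also $\xi\cdot\p_\xi h=h\ge c|\xi|$. Thus (b) holds if $\xi_0$ is a positive multiple of such a $\xi$ close to $\nu$.
\end{proof}

The next lemma provides waves of all polarizations near $x_0$, whatever the multiplicities. It is proved in Appendix \ref{app}.

\begin{lem}\label{packet}
Assume \textup{(a)}. Every $x$ in some neighbourhood of $x_0$ has the following property. Let $p$ be a vector valued polynomial, and let $w_\lambda$ be the section
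\[
\lambda^{n/4}p(y-x)\,e^{i\lambda\nu\cdot(y-x)-\lambda|y-x|^2},
\]
cut off to a coordinate neighbourhood. Then there are smooth sources $f^\lambda$, supported in a fixed compact subset of $(-\infty,0)\times B$, such that as $\lambda\to\infty$:
\begin{itemize}
\item $f^\lambda\to0$ as distributions;
\item $G_+f^\lambda(t)$ is bounded in $L^2(M)$, uniformly for $t\le0$;
\item $G_+f^\lambda(0)=w_\lambda+O(\lambda^{-\infty})$ in $C^\infty(M)$.
\end{itemize}
In particular, every real $1$-jet at $x_0$ is the jet of $G_+f(0)$ for a real source $f$ in $B$.
\end{lem}

We now compare two media. Suppose that their manifolds and bundles are identified over a neighbourhood $D$ of $\overline B$, and that their operators, inner products and densities agree on $B$. Suppose also that the first medium satisfies (b) and (c) at $x_0$.

\begin{prop}\label{probe}
There are coordinate maps $z_1,z_2$ near $x_0$ with $z_j(x_0)=0$, a neighbourhood $Z$ of $0\in\R^n$, and smooth positive definite symmetric bilinear forms $Q_j$ on the fibres, with the following property.

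Take a family in each medium, with the same index set $L$, $|L|\ge2$, and the same weights. Assume that the two amplitudes agree whenever the same four sources in $\R\times B$, with the same weights, are added to both families. Then for all $z\in Z$
\begin{equation}\label{probeid}
\sum_{J}Q_1\big(u_J^{(1)},u^{(1)}_{L\setminus J}\big)(0,z_1^{-1}(z))
=\sum_{J}Q_2\big(u_J^{(2)},u^{(2)}_{L\setminus J}\big)(0,z_2^{-1}(z)),
\end{equation}
where $J$ runs over the nonempty proper subsets of $L$.
\end{prop}

It is important that $Z$, $z_j$ and $Q_j$ do not depend on the families.

\begin{proof}
The symbols agree at $x_0$, so (b) and (c) hold for both media. We omit the index $j$ in statements that apply to both.

\medskip
{\it Step 1. Construction of the pulses.}

\noindent Let $\psi_1$ solve $h_1(x,d\psi_1)=1$ near $x_0$, with $\psi_1(x_0)=0$ and $d\psi_1(x_0)=\xi_0$. Let $\psi_2$ solve $h_2(x,d\psi_2)=1$ with the same Cauchy data on $\p B$, which is noncharacteristic by (b). The rays are the integral curves of $\p_\xi h(x,d\psi)$, and $\psi$ grows at unit rate along them. Complete $\psi$ to coordinates $z=(\psi,y^1,\dots,y^{n-1})$, where $y$ is constant on rays, $y(x_0)=0$ and $dy^1(x_0)=\eta_0$. We give $y$ the same values on $\p B$ in both media. The rays cross $\p B$ outwards, so $z_1=z_2$ in $B$ near $x_0$.

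Choose $\delta$ small and then $\varepsilon\ll\delta$. For $|t|\le2\delta$, the tube $\{|\psi-t|+|y|\le\varepsilon\}$ then stays in the coordinate neighbourhood, and $\Gamma(x,dy^1)>0$ on it. For $-2\delta\le t\le-\delta$ it lies in $B$. We write $M_\delta=(-2\delta,2\delta)\times M$.

We use geometric optics for a simple characteristic \cite{La}. With $\varphi=\psi-t$,
\[
e^{-i\lambda\varphi}Pe^{i\lambda\varphi}=\lambda^2(\Gamma(x,d\psi)-1)-i\lambda\mathcal T+P .
\]
Here $\mathcal T$ is a real first order operator. For the unit eigenvector $e$ it satisfies $\la e,\mathcal T(\alpha e)\ra=2(\p_t+\p_\psi)\alpha+c(x)\alpha$. At each order in $\lambda$, the part of the amplitude orthogonal to $e$ is found algebraically, and the part along $e$ is found by integrating along rays.

Thus for every $b\in C_c^\infty(\{|p|+|y|<\varepsilon\})$ there is a solution of $Pw=O(\lambda^{-\infty})$, supported in the tube, with leading term $e^{\pm i\lambda\varphi}b(\varphi,y)\mathbf e(x)$. The section $\mathbf e$ is a real nonvanishing multiple of $e$, independent of $b$. We prescribe the initial values of the transport equations on $\p B$, so that the expansions for the two media agree in $B$.

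Let $\chi(t)$ be smooth, equal to $0$ for $t\le-2\delta$ and to $1$ for $t\ge-\delta$. The source $f=[P,\chi]w$ lies in $B$, and modulo $O(\lambda^{-\infty})$ it is the same for both media. We use one such $f$ for both. Then on $M_\delta$
\begin{equation}\label{pulse}
G_+f=\chi(t)\,e^{\pm i\lambda\varphi}\,b(\varphi,y)\,\mathbf e+O(\lambda^{-1})\quad\text{in }L^\infty .
\end{equation}
The same construction solves $Pu=e^{\pm i\lambda\varphi}a$ to all orders when $a$ is supported in the tube and vanishes for $t\le-2\delta$. The solution has the same form and is smaller by a factor $\lambda^{-1}$. Hence, for smooth matrices $q_1,\dots,q_k$ with $k\ge1$,
\begin{equation}\label{dress}
G_+q_1G_+\cdots q_kG_+f=O(\lambda^{-1})\quad\text{in }L^\infty(M_\delta).
\end{equation}

Let $f_1,f_2$ be sources as in \eqref{pulse}, with signs $+,-$ and profiles $b_1,b_2$. Let $f_3,f_4$ be the reflections in $t$ of such sources, with signs $+,-$ and profiles $b_3,b_4$. We call these four sources the pulses and add them to $L$, with weights
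\[
10m,\quad 20m,\quad -5m,\quad -25m-\sigma_L,\qquad\text{where } m>\sigma_*+\sum_{i\in L}|\sigma_i| .
\]
The total weight is zero, and all nonempty proper partial sums exceed $\sigma_*$ in absolute value. If a set of indices contains some but not all of the pulses, the sign of its weight depends only on the pulses in it.

\medskip
{\it Step 2. The limit $\lambda\to\infty$.}

\noindent In each tree of the amplitude, consider the smallest subtree that joins the four pulses. The branches attached to it sum to fields $u_J$ with $J\subset L$, which are smooth and independent of $\lambda$. A vertex of degree two in the subtree acts as multiplication by a smooth matrix. Apart from these, the subtree has either one vertex of degree four or two vertices of degree three.

Let $w_i$ be the wave that arrives from the $i$th pulse at the nearest such vertex. All operators on the way are forward for $i=1,2$ and backward for $i=3,4$. So $w_1,w_2$ vanish for $t<-2\delta$, and $w_3,w_4$ vanish for $t>2\delta$. On $M_\delta$, each $w_i$ has the form \eqref{pulse} or \eqref{dress}, or is a reflection of one of these.

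If there is one vertex of degree four, the tree has the value $\pm\int\la N(w_1,w_2,w_3),w_4\ra$. The integrand is supported in $M_\delta$. Since $L\neq\emptyset$, at least one $w_i$ has the form \eqref{dress}, so the value tends to zero.

If there are two vertices of degree three, the value is
\[
\pm\int\big\la N(w_k,w_l,u_{J'}),\,\mathcal G\,N(w_1,w_i,u_J)\big\ra,\qquad\{i,k,l\}=\{2,3,4\}.
\]
Here $\mathcal G$ is a product of smooth matrices and of operators $G_\pm$, all with the same sign. This sign is $+$ if $i=2$. If $i\ne2$, both factors $N(\cdots)$ are supported in $M_\delta$. In all cases only values on $M_\delta$ enter, and $\mathcal G$ is compact on $L^2(M_\delta)$.

Terms containing a wave \eqref{dress} again tend to zero. For $i=3$ and $i=4$ the section $N(w_1,w_i,u_J)$ oscillates like $e^{2i\lambda\psi}$ and $e^{-2i\lambda t}$ respectively. It tends to zero weakly, so these terms vanish in the limit as well. For $i=2$ the oscillations cancel. Put
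\[
H=N(\mathbf e,\mathbf e,\cdot)=2|\mathbf e|^2I+4\,\mathbf e\otimes\mathbf e,\qquad\beta=b_1b_2,\qquad\beta'=b_3b_4 .
\]
The limit of the amplitude is then a finite sum of terms
\begin{equation}\label{exchange}
\pm\int\big\la\chi(-t)^2\beta'(\psi+t,y)Hu_{J'},\ \mathcal G\big(\chi(t)^2\beta(\psi-t,y)Hu_J\big)\big\ra .
\end{equation}
The terms with $\mathcal G=G_+$ have the sign $+$ and $J'=L\setminus J$. There is one for each nonempty proper subset $J$. In all other terms $\mathcal G$ contains $G_+$ at least twice.

\medskip
{\it Step 3. Localization to a point.}

\noindent Replace $b_1$ by $e^{i\omega y^1}b_1$ and $b_3$ by $e^{-i\omega y^1}b_3$, where $\omega\to\infty$. Let $Y$ be smooth, supported in the tube, and zero for $t\le-2\delta$. Since $\Gamma(x,dy^1)$ is invertible, $Pu=e^{i\omega y^1}Y$ can be solved algebraically to any order in $\omega^{-1}$. This gives
\[
G_+(e^{i\omega y^1}Y)=\omega^{-2}e^{i\omega y^1}\Gamma(x,dy^1)^{-1}Y+O(\omega^{-3})\quad\text{in }L^2(M_\delta).
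\]
Applying this twice shows that the terms \eqref{exchange} with more than one $G_+$ are $O(\omega^{-3})$.

Write $d\mu=\gamma\,dz$ and define $Q(a,a')=\gamma\la Ha,\Gamma(x,dy^1)^{-1}Ha'\ra$. This form is positive definite. On the support of $\beta(\psi-t,y)\beta'(\psi+t,y)$ we have $|t|<\varepsilon$, so $\chi(\pm t)=1$ there. Hence $\omega^2$ times the sum of the terms \eqref{exchange} converges to
\[
\iint\beta(\psi-t,y)\,\beta'(\psi+t,y)\sum_JQ(u_J,u_{L\setminus J})\,dz\,dt .
\]
This number is the same for both media. The functions $\psi-t$, $\psi+t$, $y$ are coordinates in spacetime, and the products $\beta\beta'$ span a dense set of test functions in a fixed neighbourhood of the origin. So the integrands agree there, and taking $t=0$ gives \eqref{probeid}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec4}

A \emph{matching} consists of an open set $K$ with $U\subset K\subset M_1^\circ$, a density preserving open embedding $\Psi:K\to M_2^\circ$, and a bundle isometry $\Phi$ covering $\Psi$. We require that $\Psi$ and $\Phi$ are the identity over $U$, and that
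\[
u_I^{(2)}=\Phi u_I^{(1)}\quad\text{on }\R\times\Psi(K)
\]
for every family with sources $f_i$ in $K$ in the first medium and $\Phi f_i$ in the second. Equivalently, all corresponding amplitudes agree.

By Lemma \ref{cont}, the identity on $U$ is a matching. Taking $f=P_1\phi$ with $\phi\in C_c^\infty(\R\times K)$ shows that any matching satisfies $\Phi P_1=P_2\Phi$ over $K$.

\begin{prop}\label{extend}
Every matching with $K\ne M_1^\circ$ extends to a strictly larger one.
\end{prop}

\begin{proof}
Choose $B$ and $x_0$ by Lemma \ref{point}. In Steps 1--3, a \emph{wave} $\phi$ is a pair $\phi^{(1)}=G_+f$, $\phi^{(2)}=G_+\Phi f$, where $f$ is real and supported in $K$. Waves are evaluated at $t=0$. Since sources can be translated in time, identities proved at $t=0$ hold for all $t$.

\medskip
{\it Step 1. Excluding the boundary.}

\noindent We use waves as coordinates, as in the Poisson embedding method \cite{LLS}. By Lemma \ref{packet}, there are waves $\phi_1,\dots,\phi_r$ such that the $\phi_a^{(1)}$ form a frame of $E_1$ near $x_0$. There are also waves $\phi_1',\dots,\phi_n'$ whose first components in this frame form a coordinate system $\vartheta^{(1)}$ near $x_0$.

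Take $x_k\in B$ with $x_k\to x_0$ and $\Psi(x_k)\to x_0'\in M_2$. Since $\Phi$ is isometric, the Gram matrix of the $\phi_a^{(2)}$ at $x_0'$ equals that of the $\phi_a^{(1)}$ at $x_0$. So the $\phi_a^{(2)}$ form a frame near $x_0'$. The corresponding functions $\vartheta^{(2)}$ are therefore smooth near $x_0'$, and $\vartheta^{(2)}\circ\Psi=\vartheta^{(1)}$ near $x_k$ for large $k$. Since $\Psi$ preserves the densities, the Jacobians of $\vartheta^{(2)}$ at $\Psi(x_k)$ are bounded away from zero. Hence $\vartheta^{(2)}$ is a coordinate system near $x_0'$.

In these coordinates and frames, $\phi^{(1)}$ and $\phi^{(2)}$ have the same expression near $x_k$ and $\Psi(x_k)$, for every wave $\phi$. They thus have the same $1$-jet at $x_0$ and $x_0'$. By Lemma \ref{packet} this jet is arbitrary. At a point of $\p M_2$ it would have to satisfy the boundary condition. Hence $x_0'\in M_2^\circ$.

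We use the coordinates $\vartheta^{(j)}$ and the frames to identify a small ball $D$ centred at $x_0$ with a neighbourhood of $x_0'$, together with the bundles. The set of points of $B\cap D$ where this identification equals $\Psi$ is open, closed and nonempty. It is therefore all of $B\cap D$, and the identification of the bundles equals $\Phi$ there. After shrinking $B$ to a smaller ball tangent at $x_0$, we are in the setting of Proposition \ref{probe}. Let $V\subset z_1^{-1}(Z)$ be a neighbourhood of $x_0$ on which Lemma \ref{packet} holds.

\medskip
{\it Step 2. Recovering the linear waves.}

\noindent Let $x\in V$ and $x'=z_2^{-1}(z_1(x))$. Proposition \ref{probe}, applied to two copies of the same source with positive weights, gives
\begin{equation}\label{quad}
Q_1(\phi^{(1)},\phi^{(1)})(x)=Q_2(\phi^{(2)},\phi^{(2)})(x')
\end{equation}
for every wave. So $\phi^{(1)}(x)=0$ implies $\phi^{(2)}(x')=0$. From any wave we can subtract a combination of the $\phi_a$ to make it vanish at $x$ in the first medium. Hence $\phi^{(1)}(x)$ and $\phi^{(2)}(x')$ have the same components in the frames. For the waves $\phi_a'$ this says that $x'=x$. Returning to \eqref{quad}, we conclude that
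\begin{equation}\label{lin}
z_1=z_2,\qquad\phi^{(1)}=\phi^{(2)},\qquad Q_1=Q_2=:Q\qquad\text{on }V .
\end{equation}

\medskip
{\it Step 3. Gluing.}

\noindent Every real $\phi\in C_c^\infty(\R\times K)$ gives a wave $(\phi,\Phi\phi)$, with source $P_1\phi$. Let $y\in K$, and apply \eqref{lin} to such waves supported arbitrarily close to $y$. We find that a point $x\in V$ is identified with $\Psi(y)$ if and only if $x=y$, and that in this case the two identifications of the fibres agree. So $\Psi$ extends to an open embedding of $K\cup V$, and $\Phi$ extends to a bundle isomorphism.

We do not yet know that the extension preserves inner products and densities. To a source $f$ in $K\cup V$ we therefore associate the source $\tilde f$ in the second medium defined by
\[
\la\tilde f,\Phi w\ra\,\mu_2=\Psi_*(\la f,w\ra\,\mu_1)\quad\text{for all }w .
\]
Over $K$ we have $\tilde f=\Phi f$. Over $V$, in our identification, $\tilde f=Sf$ for a smooth invertible matrix $S(x)$.

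\medskip
{\it Step 4. Moving the sources.}

\noindent Let $(\mathrm S_\ell)$ be the statement that corresponding amplitudes agree when at most $\ell$ sources are supported in $V$ and the others in $K$. We know $(\mathrm S_0)$. Assume $(\mathrm S_\ell)$. We claim that
\begin{equation}\label{claim}
d_I:=u_I^{(1)}-u_I^{(2)}=0\quad\text{on }\R\times V
\end{equation}
for every family with at most $\ell$ sources in $V$ and the others in $K$. By Lemma \ref{sym}, this implies $(\mathrm S_{\ell+1})$, since we may give the role of $f_*$ to a source in $V$.

We prove \eqref{claim} by induction on $|I|$. Add an index $0$, with a source in $B$ and a weight so large that $\sigma_0+\sigma_J>\sigma_*$ for all $J\subset I$. Let $L=I\cup\{0\}$. Proposition \ref{probe} applies because of $(\mathrm S_\ell)$. We have $d_{\{0\}}=0$ by \eqref{lin}, and $d_J=0$ for $|J|<|I|$ by the induction hypothesis. Thus \eqref{probeid} reduces to
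\begin{equation}\label{top}
Q(u_{\{0\}},d_I)=-\sum_{i\in I}Q\big(u^{(1)}_{\{i\}},d_{L\setminus\{i\}}\big)\quad\text{on }\{0\}\times V .
\end{equation}
The right hand side is zero if $|I|=1$.

Fix $x\in V$ and a real vector $p$. Let the source with index $0$ be the source $f^\lambda$ of Lemma \ref{packet} for the constant polynomial $p$. The norm $\|G_+f^\lambda(t)\|_{L^2}$ is the same in both media. Indeed, by the spectral theorem it is determined by the matrix elements of $R(s)$ between sections supported in $K$, and these agree. So in both media $u_{\{0\}}$ is bounded for $t\le0$ and tends to zero weakly in $L^2_{t,x}$.

If $|I|\ge2$, each $u^{(j)}_{L\setminus\{i\}}$ is a finite sum of terms $G_+q_1\cdots G_+q_ku^{(j)}_{\{0\}}$, with $k\ge1$ and smooth matrices $q_1,\dots,q_k$ independent of $\lambda$. By compactness these terms tend to zero in $L^2$ at $t=0$. Hence the right hand side of \eqref{top} tends to zero in $L^2$ near $x$. The $L^2$ norm of the left hand side near $x$ tends to a positive multiple of $|Q(p,d_I(0,x))|$. Since $p$ and $x$ were arbitrary, \eqref{claim} follows.

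Thus $(\mathrm S_\ell)$ holds for all $\ell$. By a partition of unity, all corresponding fields with sources in $K\cup V$ agree on $K\cup V$.

\medskip
{\it Step 5. Recovering the coefficients.}

\noindent For $\phi\in C_c^\infty(\R\times V)$, the source $P_1\phi$ produces the field $\phi$ in the first medium. Hence $SP_1\phi=P_2\phi$. The coefficients of $\p_t^2$ give $S=I$, and then $A_1=A_2$ on $V$. Next apply $P$ to the field of three such sources. This gives $N_1=N_2$, so the inner products agree on $V$. Together with $S=I$ this gives $\mu_1=\mu_2$. We have obtained a matching on $K\cup V$, and $x_0\in V\setminus K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The union of a chain of matchings is a matching, since a family has finitely many compactly supported sources. By Zorn's lemma there is a maximal matching, and Proposition \ref{extend} gives $K=M_1^\circ$. The inverse of a matching is a matching for the reversed pair of media. If $\Psi(K)\neq M_2^\circ$, we could extend the inverse, contradicting maximality. So $\Phi$ is unitary from $L^2(M_1;E_1)$ onto $L^2(M_2;E_2)$. It intertwines the operators $G_+$, hence the resolvents, and therefore $A_1$ and $A_2$.
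\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Using local orthonormal frames and a quadratic partition of unity, we can write $-\Delta_j=\sum X_i^*X_i$. A bracket generating distribution has rank at least two, so (S) holds. In Theorem \ref{thm1} the isometry $\Phi$ is multiplication by $\pm1$, and the sign is $+$ because it is so over $U$. The principal symbols show that $\Psi$ is a sub-Riemannian isometry. Applying the operators to the constant function $1$ gives $q_2\circ\Psi=q_1$.
\end{proof}

\section{Simultaneous recovery of boundary and elastic coefficients}\label{sec5}

The following lemma is the reason why no genericity is needed.

\begin{lem}\label{simple}
Let $n\in\{2,3\}$ and let $C$ be any positive definite stiffness tensor. Then the matrix $\Gamma_{ik}(\xi)=\sum_{j,l}C_{ijkl}\xi_j\xi_l$ has a simple eigenvalue for some $\xi$.
\end{lem}

\begin{proof}
Otherwise $\Gamma(\xi)$ is a multiple of the identity for every $\xi$, since $n\le3$. From $\Gamma_{11}=\Gamma_{22}$ we get $C_{1111}=C_{1212}=C_{2222}$. The coefficient of $\xi_1\xi_2$ in $\Gamma_{12}=0$ gives $C_{1122}=-C_{1212}$. Hence $C_{1111}+2C_{1122}+C_{2222}=0$. This contradicts the positivity of $C$ on $e_1\otimes e_1+e_2\otimes e_2$.
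\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\phi\in C_c^\infty((0,T)\times U;\R^n)$ be small, and let $f$ be the source for which $\phi$ solves the first equation. The data show that $\phi$ also solves the second equation in $U$ with the same source. Comparing the linear and the cubic terms gives $\rho_1=\rho_2$ and $\kappa_1=\kappa_2$ on $U$.

After division by $\rho$, the problem \eqref{elastic} takes the form \eqref{main}, with
\[
\la a,b\ra=\frac\kappa\rho\,a\cdot b,\qquad d\mu=\frac{\rho^2}\kappa\,dx,\qquad Au=-\rho^{-1}\operatorname{div}(C\nabla u).
\]
By Korn's inequality, the traction free problem is elliptic and $A$ is self-adjoint and nonnegative. Lemma \ref{simple} gives (E), so Theorem \ref{thm1} provides $\Psi$ and $\Phi$.

The kernel of $A_j$ consists of the rigid motions $r(x)=b+Wx$ with $W$ antisymmetric. Thus $\Phi r$ is a rigid motion. It equals $r$ on $U$, and hence everywhere. In other words,
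\[
\Phi(x)(b+Wx)=b+W\Psi(x)\quad\text{for all }b,\ W\text{ and }x\in\Omega_1 .
\]
Taking $W=0$ gives $\Phi(x)=I$, and varying $W$ then gives $\Psi(x)=x$. So $\Omega_1=\Omega_2$. Equality of the inner products and the densities gives $\rho_1=\rho_2$ and $\kappa_1=\kappa_2$. Finally, the principal symbol determines $S_{ik,jl}=\frac12(C_{ijkl}+C_{ilkj})$, and
\[
C_{ijkl}=S_{ik,jl}+S_{jk,il}-S_{ij,kl}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Push the boundary slightly outwards along a small set $\Sigma'\Subset\Sigma$. This adds the same open set $U$ to both domains and gives smooth domains $\widetilde\Omega_j$. Since the coefficients agree to infinite order on $\Sigma$, they have a common smooth extension to $\overline U$.

Let $\tilde u_1$ solve \eqref{elastic} in $\widetilde\Omega_1$ with a small source in $U$. Its traction $g$ on $\p\Omega_1$ is smooth, small and supported in $\overline{\Sigma'}$. Let $u_2$ be the solution in $\Omega_2$ with traction $g$. By assumption and causality, $u_2$ and $\tilde u_1$ have the same displacement on $\Sigma$. Hence the function equal to $u_2$ in $\Omega_2$ and to $\tilde u_1$ in $U$ is a bounded finite energy solution in $\widetilde\Omega_2$. Such solutions are unique by the energy estimate. So the source-to-solution maps on $U$ agree, and Theorem \ref{thm3} applies.
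\end{proof}

\appendix
\section{}\label{app}

We prove Lemma \ref{packet}. The propagation estimate in the proof is the standard one for symmetric systems, see \cite{Iv}.

\begin{proof}[Proof of Lemma \ref{packet}]
Choose an orthonormal frame, conjugate by the square root of the density, and place the coordinate patch in a torus. By (a), there is a positive self-adjoint elliptic classical pseudodifferential operator $\widetilde A$ of order two on the torus that agrees with $A$ microlocally near $(x_0,\nu)$. The operator $\Lambda=\widetilde A^{1/2}$ is classical of order one, and its principal symbol $\Lambda_0$ is Hermitian.

Let $v(t)=e^{-it\Lambda}w_\lambda$. We use semiclassical wave front sets with parameter $\lambda^{-1}$. The wave front set of $v(0)$ is contained in $\{(x,\nu)\}$. Since the evolution commutes with functions of $\Lambda$, the family $v(t)$ is microlocalized in a compact set disjoint from the zero section.

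Let $g(t,y,\eta)$ be a real scalar function with $g(0,x,\nu)\ge0$. Suppose that the Hermitian matrix $\p_tg+\{\Lambda_0,g\}$ is nonnegative near the wave front set of $v$. We claim that $g\ge0$ on this wave front set for $t\ge0$.

To see this, let $a=\theta(-g-\epsilon)$, where $\epsilon>0$ and $\theta$ is smooth, nondecreasing and zero exactly on $(-\infty,0]$. Cut $a$ off outside a neighbourhood of the wave front set. Since $a$ is scalar, the leading symbol of $\p_t\operatorname{Op}(a^2)+i[\Lambda,\operatorname{Op}(a^2)]$ is $-2\theta\theta'\,(\p_tg+\{\Lambda_0,g\})\le0$ there. The sharp G\aa rding inequality for systems gives
\[
\frac d{dt}\big(\operatorname{Op}(a^2)v,v\big)_{L^2}\le C\lambda^{-1}\|\operatorname{Op}(\tilde a)v\|^2+O(\lambda^{-\infty}),
\]
where $\tilde a$ is supported in $\{g<0\}$. So a microlocal bound $O(\lambda^{-k})$ for $v$ on $\{g<0\}$ improves to $O(\lambda^{-k-1/2})$, and the claim follows by induction. The same argument applies backwards in time.

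First take $g=Ct\pm g_0$, where $C$ is large and $g_0$ runs over local phase space coordinates centred at $(x,\nu)$. This confines the wave front set to $|y-x|+|\eta-\nu|\le C|t|$. Next, Euler's identity gives
\[
\{\Lambda_0,\nu\cdot y\}=\nu\cdot\p_\eta\Lambda_0=\Lambda_0>0\quad\text{at }(x_0,\nu).
\]
We may therefore apply the claim to $\nu\cdot(y-x)-ct$ with a small $c>0$, and to its time reversed version. For $x$ near $x_0$ and $-2\delta\le t\le0$, with $\delta$ small, the wave front set of $v(t)$ thus satisfies
\[
|y-x|+|\eta-\nu|\le C|t|,\qquad\nu\cdot(y-x)\le-c|t| .
\]
In particular, $Pv=O(\lambda^{-\infty})$ in the coordinate patch.

Fix $\delta$ small and let $|x-x_0|\ll\delta$. For $-2\delta\le t\le-\delta$, the points $y$ above lie in a fixed compact subset of $B$. Let $\zeta\in C_c^\infty(B)$ equal one near this set, and put $f^\lambda=\zeta[P,\chi]v$ with $\chi$ as in \eqref{pulse}. For $t\le0$, the wave $G_+f^\lambda$ equals $\chi v$, cut off to the patch, up to $O(\lambda^{-\infty})$ in $C^\infty$. This gives the second and third assertions. The first holds because the wave front set avoids $\eta=0$.

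Finally, let $x=x_0$ and let $p$ range over the polynomials of degree at most one. The map from $p$ to the $1$-jet of $w_\lambda$ at $x_0$ is invertible, and its inverse is polynomially bounded in $\lambda$. So all $1$-jets are attained when $\lambda$ is large. Taking real parts completes the proof.
\end{proof}

\end{document}
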